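\documentclass[letterpaper,DIV=17]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\hb}{\mathsf h}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\kl}{kl}

\begin{document}
\title{The exact mixing threshold of Ising $p$-spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
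\maketitle

\begin{abstract}
For every sufficiently large fixed $p$, we determine the exact inverse temperature at which fast mixing of Glauber dynamics for the Ising $p$-spin glass ends. It is the point where an explicit formula, the annealed complexity of the Thouless--Anderson--Palmer (TAP) equations, changes sign. Below this point the relaxation time is of order $N$. Above it, every single-flip dynamics needs exponential time. The proof shows that each trap of the dynamics produces a TAP solution, and then counts these solutions.
\end{abstract}

\section{Introduction}
\subsection{Main result}
Given independent standard normal variables $g_{j_1,\dots,j_p}$, the Ising $p$-spin glass and its Gibbs measure are
\[
H(\sigma)=-N^{-(p-1)/2}\sum_{j_1,\dots,j_p=1}^N g_{j_1,\dots,j_p}\sigma_{j_1}\cdots\sigma_{j_p},\qquad \pi(\sigma)\propto e^{-\beta H(\sigma)},\qquad \sigma\in\{-1,1\}^N .
\]
One step of Glauber dynamics resamples a uniformly chosen spin from its conditional law under $\pi$. We write $1-\lambda_2$ for its spectral gap. The mixing time $\tmix$ is the number of steps needed to come within total variation distance $1/4$ of $\pi$ from the worst initial state.

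Put $\xi(q)=\beta^2q^p$ and define
\begin{equation}\label{eq:Sigma}
\Sigma_p(\beta)=\sup_{\substack{1/2\le q<1\\ a\in\mathbb R}}\ \inf_{\lambda\in\mathbb R}\left\{-\frac{a^2}{2\xi''(q)}-a(1-q)+\ln\int_{\mathbb R}\exp\Big(-\frac{(u-a\tanh u)^2}{2\xi'(q)}+\lambda(\tanh^2u-q)\Big)\frac{du}{\sqrt{2\pi\xi'(q)}}\right\},
\end{equation}
\begin{equation}
\beta_*(p)=\inf\{\beta>0 : \Sigma_p(\beta)\ge0\}.
\end{equation}

\begin{theorem}\label{thm:main}
There is $p_0\in\mathbb N$ such that for each $p\ge p_0$ one has $0<\beta_*(p)<\infty$ and the following holds.
\begin{enumerate}
\item If $0<\beta<\beta_*(p)$, then Glauber dynamics satisfies
\[
\lim_{N\to\infty}\PP\Big(1-\lambda_2\ge\frac{1-p^{-1/4}}N\ \text{ and }\ \tmix\le N^2\Big)=1 .
\]
\item If $\beta>\beta_*(p)$, there is $c>0$ such that $\lim_{N\to\infty}\PP(\tmix\ge e^{cN})=1$. This holds for every irreducible aperiodic chain which preserves $\pi$ and flips at most one spin per step.
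\end{enumerate}
\end{theorem}
Section~\ref{sec:proof} contains the proof.

\subsection{Discussion}
Let $\beta_{\rm sl}(p)$ denote the onset of exponentially slow worst-case mixing, and let $\beta_c=\sqrt{2\ln2}$. Kouraich and Warzel \cite{KW} proved $\beta_{\rm sl}(p)\le C(\ln p)/p$ for large $p$, and their argument allows any $C>1/(2\beta_c)$. Fast mixing was shown for $\beta<c/\sqrt{p^3\ln p}$ in \cite{ABXY,AJK24}. The precise value of $\beta_{\rm sl}(p)$ is posed as an open problem in \cite{KW}. Theorem~\ref{thm:main} solves it for large $p$:
\[
\beta_{\rm sl}(p)=\beta_*(p).
\]
This is an identity at fixed $p$, with no error term. It shows in particular that there is a single sharp transition, with no range of temperatures in which mixing is superpolynomial but subexponential. The gap does not close gradually: at every $\beta<\beta_*(p)$ it is at least $1-p^{-1/4}$ times the gap of independent spins. The transition takes place well before shattering, which was established on the scale $\sqrt{(\ln p)/p}$ in \cite{Al}, following \cite{GJK}.

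The expression \eqref{eq:Sigma} comes from physics. It is the annealed growth rate of the number of solutions of the TAP equations \cite{TAP}, computed by Bray and Moore \cite{BM} for $p=2$ and by Rieger \cite{Rie} for general $p$; see also \cite{CLR}, and \cite{FMM,Bou} for mathematical work on TAP complexity. That such solutions govern metastability is the picture of \cite{BBM}. Our contribution is to prove that this count decides the mixing time, in both directions.

We do not treat small $p$, the point $\beta=\beta_*(p)$, or random initialization. We also do not obtain the expected bound $O(N\ln N)$ in part 1.

\bigskip\noindent
\textbf{Related models and other dynamics.} For $p=2$, optimal mixing is known for $\beta$ below half the critical value \cite{Wang}, and a spectral gap throughout the high-temperature phase is announced in \cite{OAI}. Simulated annealing samples in that phase \cite{DHMR}. For the spherical model with $p\ge4$, Ben Arous and Jagannath \cite{BJ} proved slow mixing below the temperature found in \cite{BBM} and asked whether this temperature is sharp. Annealing can succeed in that model even when traps are present \cite{HMRW}.

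\section{Proof}\label{sec:proof}
The fast-mixing proof has three steps. First, a Bochner inequality gives the gap unless some measure which is almost stationary, in a sense close to \cite{LMRRW}, charges atypical configurations. Second, such a measure produces an approximate TAP solution. Third, a first moment bound excludes these solutions when $\Sigma_p(\beta)<0$. When $\Sigma_p(\beta)>0$, a second moment bound produces a solution, and this solution yields a bottleneck.

The Bochner method for spin systems goes back to \cite{BCDP}, and Wang \cite{Wang} combined it with a two-spin estimate for $p=2$. Here the interaction matrix has norm at least of order $\ln p$ near the threshold, and we exploit that it averages out as the spins move. Uniform TAP estimates are due to Subag \cite{Sub} and to Chen, Panchenko and Subag \cite{CPS}; we prove the version we need. We also use the entropy telescoping of \cite{AJK21,CE} and Frieze's combination of second moments with concentration \cite{Fri}.

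\subsection{Notation and the good event}
Set
\[
\ell=\ln p,\qquad r=p^{-9/10},\qquad \bar\beta=\frac{1.1\,\ell}{2\beta_c\,p}.
\]
Until Section~\ref{sec:final}, $p$ is large and $0<\beta\le\bar\beta$, so that $\beta p\le\ell$. The constants $C,c$ are absolute. The constants $K$, and those in $O(\cdot)$, may depend on $p$ and $\beta$. Statements involving $o(\cdot)$ concern sequences indexed by $N$, and we pass to subsequences freely. We write $|\cdot|$ for the Euclidean or Hilbert--Schmidt norm.

Let $U$ be the multilinear extension of $-\beta H$ to $[-1,1]^N$. The terms with repeated indices form finitely many models of lower degree with prefactors $O(N^{-1/2})$. With probability tending to one, their $k$-th derivatives have norm $o(N^{1-k/2})$ uniformly. They only affect $o(\cdot)$ terms below, and we suppress them. Thus $U=U_G$ is homogeneous of degree $p$ and linear in a standard Gaussian vector $G$. Its covariance is $N\xi(\ip m{m'}/N)+O(1)$, and this formula may be differentiated.

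For a configuration $\sigma$ we abbreviate
\[
e=\frac{U(\sigma)}{\beta N},\quad h=\nabla U(\sigma),\quad t_i=\tanh h_i,\quad v_i=1-t_i^2,\quad J=\nabla^2U(\sigma),\quad T=\nabla^3U(\sigma).
\]
We put $\|x\|_\sigma^2=|x|^2+p\ip x\sigma^2/N$. We let $\varsigma(\sigma)$ be the supremum of $|J[x,x']|$ over unit vectors $x,x'$ with at most $rN$ nonzero entries.

For $m\in[-1,1]^N$ write
\[
q=|m|^2/N,\qquad D=\operatorname{diag}(1-m_i^2),\qquad b=\xi''(q)(1-q),\qquad \kappa(q)=\tfrac12\xi''(q)(1-q)^2 .
\]
Let $\hb(x)$ be the entropy of a spin with mean $x$, and $\kl(x\|x')$ the relative entropy of two such spins. The TAP functional and its residual are
\begin{align*}
F(m)&=U(m)+\sum_i\hb(m_i)+\frac N2\big(\xi(1)-\xi(q)-\xi'(q)(1-q)\big),\\
\cR(u)&=-\nabla F(m)=u+bm-\nabla U(m),\qquad m=\tanh u .
\end{align*}
Set $\mathcal J(m)=D^{1/2}(-\nabla^2F)D^{1/2}=I+D^{1/2}\big(b+2b'(q)mm^\top/N-\nabla^2U\big)D^{1/2}$. For $s\in\{-1,1\}^N$, let
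\[
\cK_s=\{m\in[-1,1]^N:\ip ms\ge(1-2r)N\}.
\]
This convex set contains the Hamming ball of radius $rN$ around $s$, and $1-q\le4r$ on it.

A probability measure $\nu$ on $\{-1,1\}^N$ has mean $m(\nu)$, entropy $S(\nu)$ and free energy $\cF(\nu)=S(\nu)+\nu(U)$. We call $\nu$ \emph{pure} if its covariance matrix satisfies $|\operatorname{Cov}\nu|=o(N)$. The pinning lemma \cite{Mon,RT} states that for every $\nu$ and $k$ there are at most $k$ spins such that, after conditioning on them, $|\operatorname{Cov}|^2\le CN^2/k$ on average. Hence every $\nu$ splits into pure conditional measures, up to mass $o(1)$ and at an entropy cost $o(N)$.

\begin{lemma}\label{lem:shift}
If $\nu$ is pure with mean $m$ and $|\Xi|=O(\sqrt N)$, then
\[
\nu\big(|\nabla U_\Xi-\nabla U_\Xi(m)|^2\big)=o(N),\qquad \nu(U_\Xi)=U_\Xi(m)+o(N).
\]
Moreover, $|\nabla^2U_\Xi|=O(1)$ uniformly on $[-1,1]^N$.
\end{lemma}
\begin{proof}
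Put $\Delta=(\sigma/\sqrt N)^{\otimes(p-1)}-(m/\sqrt N)^{\otimes(p-1)}$. Then $\nabla U_\Xi(\sigma)-\nabla U_\Xi(m)=M\Delta$ for a matrix with $|M|=O(\sqrt N)$. Now $\nu(|M\Delta|^2)\le|M|^2|\nu(\Delta\Delta^\top)|$. By purity, $|\nu(\Delta\Delta^\top)|^2=\nu^{\otimes2}(\ip\Delta{\Delta'}^2)\to0$. The second claim follows from Euler's identity and the last from Cauchy--Schwarz.
\end{proof}

\begin{defn}\label{def:good}
We call $G$ \emph{regular} if the following hold for $G$ and for $-G$.
\begin{enumerate}
\item[(R1)] $|\nabla^kU(\sigma)[x_1,\dots,x_k]|\le C\beta p^{k/2}N^{1-k/2}\prod_j\|x_j\|_\sigma$ for all $\sigma$, all $x_j$ and $0\le k\le3$.
\item[(R2)] At most $2^N\exp(-Np^{-4/5})$ configurations have $\varsigma>p^{-1/4}$.
\item[(R3)] No two configurations with $e\ge0.8\beta_c$ have Hamming distance in $[rN/8,rN/4]$.
\item[(R4)] Every pure $\nu$ satisfies $\cF(\nu)\le F(m(\nu))+o(N)$.
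\item[(R5)] For every $m$ with $1-q\le4r$ there is a pure $\nu$ with $|m(\nu)-m|=o(\sqrt N)$ and $\cF(\nu)\ge F(m)-o(N)$, under which $\sigma_i=m_i$ whenever $|m_i|=1$.
\item[(R6)] For every such $m$, $\tr\operatorname{Ln}\mathcal J(m)=N\kappa(q)+o(N)$. Here $\operatorname{Ln}$ is the logarithm with its argument clipped to $[1/2,2]$.
\end{enumerate}
We call $G$ \emph{$s$-typical} if, in addition, $\varsigma\le p^{-1/4}$ on the Hamming ball of radius $2rN$ around $s$. The event $\mathcal G$ requires that $G$ be regular and that, for every $s$,
\begin{equation}\label{eq:dec}
G=G_s+\Xi_s\quad\text{with $G_s$ $s$-typical and }|\Xi_s|\le2\sqrt N .
\end{equation}
\end{defn}

Lemma~\ref{lem:good} below shows $\PP(\mathcal G)\to1$. By multilinearity, (R1) gives $\|\nabla^kU\|\le KN^{1-k/2}$ on all of $[-1,1]^N$ for $k\le3$. By Lemma~\ref{lem:shift}, (R4) and (R5) survive any shift of $G$ of length $O(\sqrt N)$.

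\begin{lemma}\label{lem:concave}
If $G$ is $s$-typical, then $0.9\,I\preceq\mathcal J(m)\preceq1.1\,I$ on $\cK_s$. In particular, $F-0.9\sum_i\hb(m_i)$ is concave there, and $\det\mathcal J(m)=e^{N\kappa(q)+o(N)}$.
\end{lemma}
\begin{proof}
Let $|z|=1$ and $x=D^{1/2}z$, so that $|x|\le1$ and $\sum_i|x_i|\le2\sqrt{rN}$. Sort the entries of $x$ by size and cut them into blocks of length $rN$. The norms of the blocks sum to at most $3+o(1)$.

The matrix $\nabla^2U(m)$ is the average of $J$ under the product measure with mean $m$. This measure is concentrated within distance $2rN$ of $s$. Hence $|\nabla^2U(m)[x,x]|\le9p^{-1/4}+o(1)$. The two terms containing $b$ contribute at most $C\ell^2r(1+pr)$.
\end{proof}

\subsection{Deterministic spectral gap bound}
Let $Q_if=f-\pi(f\mid\sigma_j,\,j\ne i)$, and put $L=-\sum_iQ_i$ and $\cE(f)=\sum_i\|Q_if\|^2_{L^2(\pi)}$. The Glauber kernel is $I+L/N$. We call $\nu$ \emph{locally stationary} if $\cE(\sqrt{d\nu/d\pi})=o(N)$. For a large absolute constant $C_0$, fixed in Lemma~\ref{lem:dichotomy}, let
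\[
\cS=\{\sigma:|e|\le C_0/\sqrt p,\ \varsigma\le2p^{-1/4}\}.
\]

\begin{prop}\label{prop:gap}
Let $G$ be regular, and suppose that $\nu(\cS)\to1$ for every locally stationary $\nu$. Then the gap of $-L$ is at least $1-p^{-1/4}$ for large $N$.
\end{prop}

We identify functions with their multilinear extensions and set
\[
X_i=\partial_if,\qquad X_{ij}=\partial_i\partial_jf,\qquad Y_i=\sqrt{v_i}\,X_i,\qquad w_i=v_iX_i .
\]
Then $Q_if=(\sigma_i-t_i)X_i$ and $\cE(f)=\pi(|Y|^2)$.

\begin{lemma}\label{lem:two}
Let $i\ne j$, and let $\langle\cdot\rangle$ denote expectation under $\pi$ given all other spins. Then
\[
\langle Q_if\,Q_jf\rangle\ge\Big\langle\tfrac12v_iv_jX_{ij}^2-J_{ij}w_iw_j-Ce^{C|J_{ij}|}\big(J_{ij}^2|t_it_jY_iY_j|+|J_{ij}|^3(Y_i^2+Y_j^2)\big)\Big\rangle .
\]
\end{lemma}
\begin{proof}
Write $\gamma=J_{ij}$. The conditional weights have the form $Z^{-1}e^{a_1\sigma_i+a_2\sigma_j+\gamma\sigma_i\sigma_j}$, and $X_i=x+z\sigma_j$, $X_j=y+z\sigma_i$ with $z=X_{ij}$. Since $\sigma_i-t_i=\sigma_ie^{-\sigma_ih_i}/\cosh h_i$,
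\[
\langle Q_if\,Q_jf\rangle=Z^{-1}\sum_{\sigma_i,\sigma_j}\sigma_i\sigma_je^{-\gamma\sigma_i\sigma_j}Y_iY_j .
\]
Put $\alpha_k=\tanh a_k$ and $V=(1-\alpha_1^2)(1-\alpha_2^2)$. Consider
\[
\Phi=V^{-1}\langle Q_if\,Q_jf+\gamma w_iw_j\rangle .
\]
This is a quadratic form in $(x,y,z)$ without $x^2$ and $y^2$ terms. Its coefficients are smooth in $(\alpha_1,\alpha_2,\gamma)\in[-1,1]^2\times\mathbb R$. To first order in $\gamma$, its two parts equal $z^2-\gamma(x+\alpha_2z)(y+\alpha_1z)$ and $\gamma(x+\alpha_2z)(y+\alpha_1z)$, so the first-order terms cancel. Reversing either spin shows that the coefficient of $\gamma^2xy$ is odd in both $\alpha_1$ and $\alpha_2$. For $|\gamma|$ below a small absolute constant, it follows that
\[
\Phi\ge0.9z^2-C\gamma^2|\alpha_1\alpha_2xy|-C|\gamma|^3(x^2+y^2).
\]
Now use $|x-X_i|=|y-X_j|=|z|$, $|\alpha_1-t_i|\le|\gamma|$, $|\alpha_2-t_j|\le|\gamma|$ and $|\ln(v_iv_j/V)|\le4|\gamma|$.

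For larger $|\gamma|$, each of $|\langle Q_if\,Q_jf\rangle|$, $|\gamma\langle w_iw_j\rangle|$ and $\langle v_iv_j\rangle z^2$ is at most $Ce^{C|\gamma|}\langle Y_i^2+Y_j^2\rangle$. The cubic error term then suffices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Suppose $-Lf=\lambda f$ with $0<\lambda\le1$ and $\cE(f)=1$. Put $\Theta=\sum_{i\ne j}\pi(v_iv_jX_{ij}^2)$. Expanding $\lambda=\|Lf\|^2$ and using Lemma~\ref{lem:two} gives
\begin{equation}\label{eq:bochner}
\lambda\ge1+\tfrac12\Theta-\pi(J[w,w])-C\sum_{i,j}\pi\Big(Y_i^2e^{C|J_{ij}|}\big(J_{ij}^2t_j^2+|J_{ij}|^3\big)\Big).
\end{equation}

\emph{Localization on $\cS$.} Since $\|J\|\le K$, \eqref{eq:bochner} gives $\Theta\le K$. The discrete product rule gives
\begin{equation}\label{eq:product}
(\partial_kY_i)^2+(\partial_kw_i)^2\le Ce^{C|J_{ik}|}\big(v_iX_{ik}^2+J_{ik}^2Y_i^2\big).
\end{equation}
Hence $\cE(|Y|)\le\sum_{i,k}\pi(v_k(\partial_kY_i)^2)\le K$. So $|Y|^2\pi$ is locally stationary, and $\pi(1_{\cS^c}|Y|^2)=o(1)$. By Cauchy--Schwarz, $\cS^c$ contributes only $o(1)$ to the estimates below.

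\emph{Bounds on $\cS$.} By (R1) and Euler's identity, every configuration satisfies
\begin{equation}\label{eq:fields}
|h-\beta p\,e\,\sigma|^2\le C(\beta p)^2N/p .
\end{equation}
Thus $|t|^2\le C\ell^2N/p$ on $\cS$. Also, on $\cS$ any $rN$ entries of a row of $J$ have norm at most $2p^{-1/4}$. Cut the row into such blocks, sorted by $|t_j|$ or by $|J_{ij}|$. This yields
\[
\sum_jJ_{ij}^2\le Cp^{2/5},\qquad\sum_jJ_{ij}^2t_j^2\le Cp^{-1/2},\qquad\sum_j|J_{ij}|^3\le Cp^{-3/4}+o(1).
\]
So the last term of \eqref{eq:bochner} is at most $Cp^{-1/2}+o(1)$. Further, $\ip w\sigma=-Lf+\sum_i\sigma_it_iQ_if$. It follows that
\[
\pi(1_\cS\|w\|_\sigma^2)\le C\ell^2 .
\]

\emph{Averaging the interaction.} Euler's identity reads $(p-2)J=T[\sigma-t]+T[t]$. For any function $g$ one has $\pi((\sigma_k-t_k)g)=\pi(v_k\partial_kg)$. Since $T_{ijk}$ does not depend on $\sigma_k$,
\[
(p-2)\,\pi(J[w,w])=\pi(T[t,w,w])+2\sum_{i,j,k}\pi\big(v_kT_{ijk}(w_i-\sigma_k\partial_kw_i)\partial_kw_j\big).
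\]
The part quadratic in $\partial_kw$ is $O(N^{-1/2})$, because each matrix $(T_{ijk})_{i,j}$ has operator norm $O(N^{-1/2})$. By (R1),
\[
|T[w]|\le C\ell\sqrt p\,\|w\|_\sigma,\qquad|T[t,w,w]|\le C\ell^2\sqrt p\,\|w\|_\sigma^2\quad\text{on }\cS .
\]
By \eqref{eq:product}, $\pi(1_\cS\sum_kv_k|\partial_kw|^2)\le C(\Theta+p^{2/5})$. Altogether,
\[
\pi(J[w,w])\le Cp^{-1/2}\big(\ell^4+\ell^2\sqrt{\Theta+p^{2/5}}\big)+o(1).
\]
Inserting this into \eqref{eq:bochner} and minimizing over $\Theta$ gives $\lambda\ge1-C\ell^2p^{-3/10}-o(1)$.
\end{proof}

\subsection{Locally stationary measures and the TAP equations}
Total variation distance is controlled by Hellinger distance. A locally stationary $\nu$ therefore satisfies
\begin{equation}\label{eq:LS}
\sum_i\nu\Big(\big(\nu(\sigma_i\mid\sigma_j,\,j\ne i)-t_i\big)^2\Big)\le4\,\cE\big(\sqrt{d\nu/d\pi}\big)=o(N).
\end{equation}
Suppose $\theta:\{-1,1\}^N\to[0,1]$ changes by $O(N^{-1/2})$ under each flip, and $\nu(\theta^2)$ stays away from zero. By the product rule, the normalization of $\theta^2\nu$ is again locally stationary. By (R1), Lipschitz functions of $e$ and $\varsigma$ may serve as such cutoffs.

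\begin{lemma}\label{lem:dichotomy}
Let $G$ be regular. If a locally stationary $\nu$ has $\nu(\cS)\not\to1$, then some locally stationary measure is supported in $\{e\ge0.8\beta_c\}$.
\end{lemma}
\begin{proof}
Using finitely many cutoffs, it suffices to exclude two cases.

First, suppose $\nu$ is supported in $\{|e-e_0|\le p^{-2}\}$, where $|e_0|\ge C_0/\sqrt p$ and $e_0\le0.85\beta_c$. By \eqref{eq:fields}, all but a fraction $C/(pe_0^2)$ of the sites have $\sigma_ih_i/(\beta pe_0)\in[0.99,1.01]$. The field $h_i$ does not depend on $\sigma_i$. So \eqref{eq:LS} determines how often, among sites with $|h_i|/(\beta p|e_0|)\in[0.99,1.01]$, the product $\sigma_ih_i$ has the sign opposite to $e_0$. These sites must be exceptional, which forces
\begin{equation}\label{eq:balance}
\exp\big(-2.02\,\beta p\max(e_0,0)\big)\le\frac C{pe_0^2}.
\end{equation}
For $C_0$ large, this fails at all $e_0\le-C_0/\sqrt p$ and at $e_0=C_0/\sqrt p$. It also fails at $e_0=0.85\beta_c$, since $1.01\cdot0.85\cdot1.1<1$. The function $2.02\beta pe_0-\ln(pe_0^2)$ is convex, so \eqref{eq:balance} fails in between as well.

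Second, suppose $\nu$ is supported in $\{|e|\le2C_0/\sqrt p,\ \varsigma>p^{-1/4}\}$. By (R2), its entropy relative to the uniform measure is at least $Np^{-4/5}$. By Han's inequality, \eqref{eq:LS} and \eqref{eq:fields}, the same quantity is at most $\nu(|t|^2)+o(N)\le C\ell^2N/p$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:TAP}
On $\mathcal G$, suppose that a locally stationary measure is supported in $\{e\ge0.8\beta_c\}$. Then there are $s$ and $u$ with $\tanh u\in\cK_s$ and $|\cR(u)|=o(\sqrt N)$.
\end{prop}
\begin{proof}
\emph{Step 1: reduction to typical disorder.} The Dirichlet form is additive over the connected components of the support. We may therefore keep a single component. By (R3) it lies within distance $rN/8$ of one of its points $s$. Pinning $o(N)$ spins gives a pure measure $\nu$ in this ball for which the left side of \eqref{eq:LS} is still $o(N)$.

Use \eqref{eq:dec}, and put
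\[
y=\nabla U_{\Xi_s}(m(\nu)),\qquad\Pi(m)=K_1\big(N-\ip ms-rN\big)_+,\qquad\tilde U=U_{G_s}+\ip y\cdot-\Pi .
\]
The constant $K_1$ is chosen below. The convex penalty $\Pi$ vanishes within distance $rN/2$ of $s$. Let $\tilde F$ be $F$ with $U$ replaced by $\tilde U$. Let $\mu\propto e^{\tilde U}$, with local fields $\tilde h_i$ and $\tilde t_i=\tanh\tilde h_i$. By Lemma~\ref{lem:shift}, the left side of \eqref{eq:LS} remains $o(N)$ with $\tilde t$ in place of $t$. We will show that
\begin{equation}\label{eq:goal}
\KL(\nu\|\mu)=o(N).
\end{equation}

\emph{Step 2: marginals under pinning.} Let $\omega$ be a partial configuration of positive $\nu$-probability. Let $\nu^\omega,\mu^\omega$ be the conditional measures and $Z^\omega$ the partition function of $\mu^\omega$. For $K_1$ large, $\mu^\omega$ gives mass $1-e^{-N}$ to $\cK_s$. Let $m^\omega$ maximize $\tilde F$ over the points of $\cK_s$ which agree with $\omega$.

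Let $\nu'$ be any measure on configurations in $\cK_s$ which agree with $\omega$. Splitting $\nu'$ into pure parts and using (R4) and Lemma~\ref{lem:concave} gives
\[
S(\nu')+\nu'(\tilde U)\le\tilde F(m(\nu'))+o(N)\le\tilde F(m^\omega)-0.9\sum_i\kl\big(m_i(\nu')\|m_i^\omega\big)+o(N).
\]
Together with (R5), this shows, uniformly in $\omega$,
\begin{equation}\label{eq:stab}
\ln Z^\omega=\tilde F(m^\omega)+o(N),\qquad0.9\sum_i\kl\big(m_i(\nu')\|m_i^\omega\big)\le\KL(\nu'\|\mu^\omega)+o(N).
\end{equation}
Taking for $\nu'$ the restriction of $\mu^\omega$ to $\cK_s$ gives $|m(\mu^\omega)-m^\omega|=o(\sqrt N)$.

For an unpinned site, Jensen's inequality gives $\mu^\omega(\sigma_i=\pm1)\ge\frac12e^{-2\mu^\omega(|\tilde h_i|)}$. The logarithms of these probabilities thus have sum of squares $O(N)$. By uniform integrability, we may replace $m^\omega$ by $m(\mu^\omega)$ in \eqref{eq:stab}:
\begin{equation}\label{eq:EI}
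\sum_i\kl\big(m_i(\nu^\omega)\|m_i(\mu^\omega)\big)\le1.2\,\KL(\nu^\omega\|\mu^\omega)+o(N).
\end{equation}

\emph{Step 3: telescoping.} Draw $\sigma\sim\nu$, and leave each site unpinned independently with probability $\eps$. Let $\phi(\eps)=\E\KL(\nu^\omega\|\mu^\omega)$. By the chain rule, $\eps\phi'(\eps)$ is the expectation of the left side of \eqref{eq:EI}. Hence, for each fixed $\eps>0$,
\begin{equation}\label{eq:tele}
\KL(\nu\|\mu)=\phi(1)\le\eps^{-1.2}\phi(\eps)+o(N).
\end{equation}

\emph{Step 4: few unpinned spins.} Let $\eps<r/8$, and let $B$ be the set of unpinned sites. Put $x=(\tilde t-\sigma)1_B$ and $m^0=\sigma+x$. Let $J$ now denote the Hessian of $U_{G_s}$ at $\sigma$. The set $B$ is independent of $\sigma$, and $J$ has zero diagonal and bounded norm. Therefore
\[
\E|x|^2=O(\eps N),\qquad\E|(Jx)_B|^2=O(\eps^2N).
\]
Taylor expansion at $\sigma$ shows that the gradient of $\tilde F$ at $m^0$, restricted to $B$, has mean square $O(\eps^2N)$. By strong concavity, $\E\tilde F(m^\omega)\le\E\tilde F(m^0)+O(\eps^2N)$. Expanding $\tilde F(m^0)$ as well gives
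\[
\E\ln Z^\omega\le\nu(\tilde U)+\eps\sum_i\nu\big(\tilde h_i(\tilde t_i-\sigma_i)+\hb(\tilde t_i)\big)+O(\eps^{3/2}N)+o(N).
\]
By \eqref{eq:LS}, $\sum_i\nu(\tilde h_i(\tilde t_i-\sigma_i))=o(N)$. Since conditioning reduces entropy, \eqref{eq:LS} also gives
\[
\E S(\nu^\omega)\ge\eps\sum_iS(\sigma_i\mid\sigma_j,\,j\ne i)=\eps\sum_i\nu(\hb(\tilde t_i))+o(N).
\]
Hence $\phi(\eps)\le K\eps^{3/2}N+o(N)$. Letting $\eps\downarrow0$ in \eqref{eq:tele} proves \eqref{eq:goal}.

\emph{Step 5: conclusion.} By \eqref{eq:stab} without pinning, the maximizer $m^\emptyset$ of $\tilde F$ lies within $o(\sqrt N)$ of $m(\nu)$. So $\Pi$ vanishes near $m^\emptyset$, and the constraint defining $\cK_s$ is slack. The entropy has infinite slope at $\pm1$, so $m^\emptyset=\tanh u$ is an interior critical point of $\tilde F$. Therefore
\[
|\cR(u)|=|y-\nabla U_{\Xi_s}(m^\emptyset)|=o(\sqrt N).\qedhere
\]
\end{proof}

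\subsection{Deterministic bottleneck bound}
Let $m=\tanh u$ with $1-q\le r/2$, and let $s=\operatorname{sign}u$. Let $V_m$ be the $N$-dimensional space spanned by the linear functionals $G\mapsto\partial_iU_G(m)$. For a constant $K_0$, we say that $G$ is \emph{planted at $u$} if
\[
G=G'+\Xi,\qquad G'\text{ is $s$-typical},\qquad\Xi\in V_m,\qquad|\Xi|\le K_0\sqrt N .
\]
By the covariance formula, there is then a vector $z$ with $|z|=O(\sqrt N)$ such that
\begin{equation}\label{eq:spike}
U_\Xi(m')=\xi'\big(\ip m{m'}/N\big)\ip z{m'},
\end{equation}
up to uniform errors $o(N)$ in value and $o(\sqrt N)$ in gradient.

For $0<\alpha\le r$, let $A_u=\{\sigma:\ip\sigma m\ge(q-\alpha)N\}$, a subset of $\cK_s$. Let $\partial A_u$ consist of its points with a neighbor outside $A_u$.

\begin{lemma}\label{lem:bottle}
For each small $\eta>0$ there are $\alpha,\delta>0$, depending only on $\eta,K_0,p,\beta$, with the following property. If $G$ is planted at $u$ and $|\cR(u)+\eta m|^2\le\delta N$, then $\pi(\partial A_u)\le e^{-\delta N}\pi(A_u)$ for large $N$.
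\end{lemma}
\begin{proof}
Let $m'\in\cK_s$ satisfy $\ip m{m'}=(q-\alpha)N+O(1)$. Apply Lemma~\ref{lem:concave} to $G'$, and expand \eqref{eq:spike} to second order. This gives
\begin{align*}
F(m')-F(m)&\le-\ip{\cR(u)}{m'-m}-0.45|m'-m|^2+K\alpha\sqrt N|m'-m|+K\alpha^2N+o(N)\\
&\le\big(-\eta\alpha+K\alpha^2+K\delta+o(1)\big)N .
\end{align*}
Choose first $\alpha$ and then $\delta$ so small that this is at most $-2\delta N$.

By (R5), the partition function of $A_u$ is at least $e^{F(m)-o(N)}$. Split the Gibbs measure on $\partial A_u$ into pure parts. Their means are points $m'$ as above. By (R4), the partition function of $\partial A_u$ is at most $e^{F(m)-2\delta N+o(N)}$.
\end{proof}

\subsection{Probabilistic bounds}
We use Gaussian isoperimetry in the following form: if $\PP(G\in\mathcal A)\ge1/2$, then
\begin{equation}\label{eq:iso}
\PP\big(\operatorname{dist}(G,\mathcal A)>x\big)\le e^{-x^2/2}.
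\end{equation}

\begin{lemma}\label{lem:good}
For each $s$, $G$ is $s$-typical with probability tending to one. Moreover, $\PP(\mathcal G)\to1$.
\end{lemma}
\begin{proof}
\emph{(R1)--(R3).} Differentiating the covariance gives
\[
\operatorname{Var}\nabla^kU(\sigma)[x_1,\dots,x_k]\le C\beta^2p^kN^{1-k}\prod_j\|x_j\|_\sigma^2 .
\]
A union bound over $\sigma$ and over nets yields (R1).

A unit vector with $rN$ nonzero entries has $\|x\|_\sigma^2\le2p^{1/10}$, and such vectors have a net of size $e^{Cr\ell N}$. Hence $\PP(\varsigma(\sigma)>p^{-1/4})\le\exp(-Np^{-3/4})$. Markov's inequality gives (R2). A union bound controls $\varsigma$ on the ball around $s$, which has at most $e^{Cr\ell N}$ points.

There are at most $2^Ne^{Cr\ell N}$ pairs at the distances in (R3). For each, the two values of $e$ sum to at least $1.6\beta_c$ with probability at most $2^{-1.27N}$. This proves (R3).

\emph{Fixed $m$.} Let $P_m$ be the product measure with mean $m$, and set
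\[
U_2(\sigma)=U(\sigma)-U(m)-\ip{\nabla U(m)}{\sigma-m}.
\]
On the band $\ip{\sigma-m}m=o(N)$, its covariance is $N\xi_q(x)+o(N)$, where
\[
\xi_q(x)=\xi(q+x)-\xi(q)-\xi'(q)x,\qquad x=\ip{\sigma-m}{\sigma'-m}/N .
\]
Let $Z_m=P_m(e^{U_2}1_{\rm band})$. By Markov's inequality, $\ln Z_m\le\frac N2\xi_q(1-q)+o(N)$ with probability tending to one. The Gibbs variational principle then gives (R4) for pure measures with mean $m$.

Now let $1-q\le5r$. On the band, $|x|\le6r$ and $\xi_q(x)\le\ell^2x^2/2$. By Bernstein's inequality, an overlap of size $|x|\le6r$ has $P_m^{\otimes2}$-probability at most $2e^{-cNx^2/r}$. As $\ell^2r$ is small, $\E Z_m^2\le e^{o(N)}(\E Z_m)^2$, and pairs with $x$ bounded away from zero contribute exponentially less. The Paley--Zygmund inequality and Gaussian concentration give $\ln Z_m=\frac N2\xi_q(1-q)+o(N)$. Thus the measure proportional to $e^{U_2}1_{\rm band}P_m$ has $x\to0$ in probability. It is pure, has mean $m+o(\sqrt N)$, and satisfies (R5) when $m$ lies on a fixed grid.

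For (R6), $\nabla^2U(m)$ agrees with a GOE matrix $W$ of off-diagonal variance $\xi''(q)/N$, up to perturbations of bounded rank or of Hilbert--Schmidt norm $o(\sqrt N)$. For $\theta\in[0,1]$, let $M_\theta=I+D^{1/2}(\theta b-\sqrt\theta W)D^{1/2}$. Then $\|M_\theta-I\|\le C\ell\sqrt r$ with probability tending to one. The quantity $g=N^{-1}\tr DM_\theta^{-1}$ concentrates and satisfies Pastur's equation
\[
g=\frac1N\sum_i\frac{D_{ii}}{1+\theta(b-\xi''(q)g)D_{ii}}+o(1).
\]
The right side is a contraction on $[0,10r]$ with fixed point $1-q$. Gaussian integration by parts now gives
\[
\partial_\theta\,N^{-1}\E\tr\operatorname{Ln}M_\theta=bg-\tfrac12\xi''(q)g^2+o(1)=\kappa(q)+o(1).
\]
Integrating over $\theta$ and using concentration proves (R6) at $m$.

\emph{Uniformity.} Take a product grid of mesh $\delta$. For (R4), keep it at distance $\delta$ from $\pm1$ and use a band of width $2\delta N$. For (R5), let it contain $\pm1$. By \eqref{eq:iso} and a union bound, the following holds with probability tending to one: for every grid point, $G$ is within $C\sqrt{N\ln(1/\delta)}$ of a disorder which satisfies (R1) and the estimates just proved at that point.

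By Lemma~\ref{lem:shift}, this shift changes $\cF(\nu)-F(m(\nu))$ by $o(N)$ for pure $\nu$, and it changes $\tr\operatorname{Ln}\mathcal J$ by $O(\sqrt N)$. Rounding $m$ to the grid costs $O(\sqrt\delta\,N)$. Letting $\delta\downarrow0$ slowly proves (R4)--(R6).

Finally, \eqref{eq:dec} follows from \eqref{eq:iso} and a union bound over $s$.
\end{proof}

We next put \eqref{eq:Sigma} in variational form. Let $\rho$ be a probability density for a real variable $u$, with differential entropy $S(\rho)$ and $q=\rho(\tanh^2u)$. Set
\begin{equation}\label{eq:var}
W=\frac{\rho\big((u-a\tanh u)^2\big)}{\xi'(q)}+\frac{a^2}{\xi''(q)},\qquad\Sigma(\rho,a)=S(\rho)-\tfrac12\ln(2\pi\xi'(q))-\tfrac12W-a(1-q).
\end{equation}
By the Gibbs variational principle, $\Sigma_p(\beta)$ is the supremum of $\Sigma(\rho,a)$ subject to $q\ge1/2$. It suffices to consider even $\rho$.

\begin{lemma}\label{lem:mono}
If $q\ge1/2$ and $\Sigma(\rho,a)\ge-1$, then
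\[
W\le C\ell,\qquad\xi''(q)\ge c/\ell,\qquad1-q\le C(\ln\ell)/p,\qquad a\ge0.49\ell .
\]
Consequently, if $\Sigma_p(\beta_1)\ge0$ and $\beta_1<\beta\le\bar\beta$, then $\Sigma_p(\beta)>0$.
\end{lemma}
\begin{proof}
We have
\[
S(\rho)\le\tfrac12\ln(2\pi\rho(u^2))+\tfrac12,\qquad\rho(u^2)\le2\xi''(q)W\le4p\,\xi'(q)W,\qquad|a|(1-q)\le W/4+1 .
\]
Hence $W/4\le C+\frac12\ln(pW)$, so $W\le C\ell$. Then $\frac12\le\rho(u^2)\le C\ell\,\xi''(q)\le C\ell^3q^{p-2}$, which gives the next two bounds. By Markov's inequality, some $u$ satisfies both $|u-a\tanh u|\le1$ and $1-\tanh^2u\le4(1-q)$. This forces $a\ge0.49\ell$.

For such a pair $(\rho,a)$ and all $\beta\le\bar\beta$,
\[
\beta\,\partial_\beta\Sigma(\rho,a)=W-1\ge\Big(\frac{0.49\,\ell}{\bar\beta p}\Big)^2-1>0.09 .
\]
Apply this to almost optimal pairs at $\beta_1$.
\end{proof}

Let $\varphi_\eps$ be the density of $N(0,\eps^2I_N)$. For fixed $u$, the vector $\cR(u)$ is Gaussian with mean $u+bm$ and covariance $\xi'(q)I+\xi''(q)mm^\top/N+O(1/N)$. Note that $(a+b)^2/(2\xi''(q))=a^2/(2\xi''(q))+a(1-q)+\kappa(q)$. For $q\ge1/2$, $|u|^2\le KN$ and small $\eps,\eta\ge0$ with $\eps>0$, it follows that
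\begin{multline}\label{eq:density}
\frac1N\ln\E\,\varphi_\eps(\cR(u)+\eta m)=\max_a\Big\{-\frac{|u-am|^2}{2N\xi'(q)}-\frac{a^2}{2\xi''(q)}-a(1-q)\Big\}\\
-\tfrac12\ln(2\pi\xi'(q))-\kappa(q)+O(\eps+\eta)+o(1).
\end{multline}

\begin{prop}\label{prop:first}
If $\Sigma_p(\beta)<0$, there are events of probability tending to one on which no $s,u$ as in Proposition~\ref{prop:TAP} exist.
\end{prop}
\begin{proof}
By (R1), any such $u$ has $|u|^2\le KN/2$ for a suitable $K$. Consider
\[
X=\int_{\{q\ge1/2,\ |u|^2\le KN\}}\varphi_\eps(\cR(u))\,e^{N\kappa(q)}\,du .
\]
In this domain, $q$ and the maximizing $a$ in \eqref{eq:density} range over a compact set on which $q<1$. Cover this set by finitely many small cells. In each cell, apply Chernoff's bound with an almost optimal $\lambda$ from \eqref{eq:Sigma}. This gives
\begin{equation}\label{eq:firstmoment}
\E X\le\exp\big(N(\Sigma_p(\beta)+O(\eps)+o(1))\big).
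\end{equation}

Suppose that $\mathcal G$ holds and that $s,u$ exist. Let $A$ be the Jacobian at $u$ of the residual map for the disorder $G_s$. It has the form $I+MD$ with $\|M\|\le K$, and it is similar to the matrix $\mathcal J(m)$ of $G_s$. By Lemma~\ref{lem:concave}, $\det A=e^{N\kappa(q)+o(N)}$, and $A^{-1}=I-MD^{1/2}\mathcal J^{-1}D^{1/2}$ is bounded. By Lemma~\ref{lem:shift}, the Jacobian of $\cR$ differs from $A$ by $O(1)$ in Hilbert--Schmidt norm.

Let $u'=u+\eps A^{-1}\zeta$, where $\zeta$ is standard normal. Taylor expansion gives
\[
\E_\zeta|\cR(u')|^2=\eps^2N(1+O(\eps))+o(N).
\]
Also, $u'$ lies in the domain of integration with probability tending to one. Jensen's inequality with the law of $u'$ as trial measure yields
\[
\ln X\ge N\kappa(q)-\ln\det A+\frac N2-\frac{\E_\zeta|\cR(u')|^2}{2\eps^2}-O(\eps N)-o(N)\ge-O(\eps N)-o(N).
\]
For small $\eps$, \eqref{eq:firstmoment} and Markov's inequality show that this has vanishing probability.
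\end{proof}

\begin{prop}\label{prop:second}
If $\Sigma_p(\beta)>0$, there is $\delta>0$ such that, with probability tending to one, some set $A_u$ satisfies $\pi(A_u)\le1/2$ and $\pi(\partial A_u)\le e^{-\delta N/2}\pi(A_u)$.
\end{prop}
\begin{proof}
By truncation, choose $a$ and an even, compactly supported $\rho$ with $q\ge1/2$ and $\Sigma(\rho,a)>0$. Lemma~\ref{lem:mono} applies to this pair. Let $\cU$ consist of the vectors with entries in the support of $\rho$ for which the empirical law of $(|u_i|)$ is $o(1)$-close to that of $|u|$ under $\rho$. If this error tends to zero slowly, then $\cU$ has volume $e^{NS(\rho)+o(N)}$. Define
\[
X=\int_\cU\varphi_\eps(\cR(u)+\eta m)\,1\{G\text{ is planted at }u\}\,du .
\]

\emph{First moment.} Tilting the law of $G$ by $\varphi_\eps(\cR(u)+\eta m)$ changes only its component in $V_m$. That component remains of size $O(\sqrt N)$, uniformly in $\eps,\eta\le1$. Resample it and use Lemma~\ref{lem:good}. For $K_0$ large, this shows that $G$ is planted at $u$ with tilted probability tending to one. By \eqref{eq:density}, for all small $\eta$ and $\eps$,
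\begin{equation}\label{eq:EX}
\E X\ge e^{-N\kappa(q)} .
\end{equation}
The one-point expectation in \eqref{eq:density} is constant on $\cU$ up to a factor $e^{o(N)}$. We now split $X^2$ according to $x=\ip m{m'}/N$.

\emph{Pairs with $|x|\le1-r$.} Drop the indicators. The normalized cross-covariance of $\nabla U(m)$ and $\nabla U(m')$ has norm at most $\gamma=p|x/q|^{p-2}+o(1)$, which is below $1/2$. By the bound on $W$ in Lemma~\ref{lem:mono}, the Gaussian quadratic form in each one-point density is at most $C\ell N$. The two-point expectation therefore exceeds the product of the one-point expectations by a factor of at most
\[
(1-\gamma^2)^{-N/2}e^{C\gamma\ell N}\le e^{Nx^2/4+o(N)} .
\]
Here we used that $p^2(1-r/2)^{p-4}$ is small. The set $\cU$ is invariant under sign changes. By Hoeffding's inequality, the fraction of pairs with overlap at least $|x|$ in absolute value is at most $2e^{-Nx^2/2}$. So these pairs contribute at most $e^{o(N)}(\E X)^2$ to $\E X^2$.

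\emph{Pairs with $x>1-r$.} Let $G=G'+\Xi$ be planted at $u$. Then $m'\in\cK_s$. By \eqref{eq:spike}, $\nabla U_\Xi(m')$ depends on $m'$ through two scalars. It is therefore constant up to $o(\sqrt N)$ on each of polynomially many cells, and this error changes $\varphi_\eps$ by a factor $e^{o(N)}$.

Let $F'$ be the TAP functional of $G'$. By Lemma~\ref{lem:concave}, the map $u'\mapsto-\nabla F'(m')+\eta m'$ is injective on $\{m'\in\cK_s\}$. On $\cU$ its Jacobian determinant is at least $e^{N\kappa(q)-o(N)}$. A change of variables in each cell gives
\[
\int_{\{u'\in\cU:\,x>1-r\}}\varphi_\eps(\cR(u')+\eta m')\,du'\le e^{-N\kappa(q)+o(N)} .
\]
The same holds for $x<-(1-r)$, on replacing $u'$ by $-u'$ and $G$ by $(-1)^pG$.

\emph{Conclusion.} Together with \eqref{eq:EX}, these bounds give $\E X^2\le e^{o(N)}(\E X)^2$. By Paley--Zygmund, $X\ge\E X/2$ with probability $e^{-o(N)}$. On this event, $G$ is planted at some $u\in\cU$ with
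\[
|\cR(u)+\eta m|^2\le K\eps^2\ln(1/\eps)N .
\]
Fix $\eta$, take $\alpha,\delta$ from Lemma~\ref{lem:bottle}, and then choose $\eps$ small. We obtain $\PP(\Psi\ge\delta N)\ge e^{-o(N)}$ for
\[
\Psi(G)=\sup_{u\in\cU}\ln\frac{\pi(A_u)}{\pi(\partial A_u)} .
\]
This function of $G$ is $2\beta\sqrt N$-Lipschitz. By Gaussian concentration, $\Psi>\delta N/2$ with probability tending to one. Finally, (R1) gives $\pi(A_u)\le2^{-N}e^{C(r\ell+\beta)N}\le1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:final}
\begin{proof}
Suppose $\beta\le\bar\beta$ and $\Sigma_p(\beta)<0$. By Lemma~\ref{lem:good} and Propositions~\ref{prop:first} and~\ref{prop:TAP}, on events of probability tending to one no locally stationary measure is supported in $\{e\ge0.8\beta_c\}$. Lemma~\ref{lem:dichotomy} and Proposition~\ref{prop:gap} then give $1-\lambda_2\ge(1-p^{-1/4})/N$. The Glauber kernel is positive semidefinite, and $\min\pi\ge e^{-(\ln2+C\beta)N}$. So \cite[Theorem 12.4]{LP} gives $\tmix\le N^2$.

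Suppose $\beta\le\bar\beta$ and $\Sigma_p(\beta)>0$. A single-flip chain can leave $A_u$ only from $\partial A_u$. Proposition~\ref{prop:second} and the bottleneck bound \cite[Theorem 7.4]{LP} give $\tmix\ge\frac14e^{\delta N/2}$ with probability tending to one.

For $\beta\ge\bar\beta$ we use \cite[Theorem 1.1 and the optimization at the end of Section 2.3]{KW}. It states that for each $C>1/(2\beta_c)$ and all large $p$, every such chain mixes exponentially slowly when $\beta>C(\ln p)/p$.

Comparing this with the first paragraph shows $\Sigma_p(\bar\beta)\ge0$, so $\beta_*(p)\le\bar\beta$. The bound $\xi''(q)\ge c/\ell$ in Lemma~\ref{lem:mono} shows $\beta_*(p)>0$. For $\beta<\beta_*(p)$, we have $\Sigma_p(\beta)<0$ by definition. For $\beta_*(p)<\beta\le\bar\beta$, Lemma~\ref{lem:mono} gives $\Sigma_p(\beta)>0$. This covers all cases.
\end{proof}

\noindent
\textbf{On the size of $\beta_*(p)$ and $p_0$.} In \eqref{eq:balance}, the number $2.02$ can be replaced by any number above $2$. Since $\max e\le\beta_c+o(1)$, Proposition~\ref{prop:gap} and the bound of \cite{KW} then give $\beta_*(p)=(1+o_p(1))(\ln p)/(2\beta_cp)$.

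We have not computed $p_0$. Large $p$ is needed for the inequalities that separate typical from deep configurations, for the averaging in Proposition~\ref{prop:gap}, for Lemma~\ref{lem:concave} and for the second moments. None of these introduces an error into the value of the threshold. Whether the same TAP count gives $\beta_{\rm sl}(p)$ for every $p\ge3$ remains open.

\end{document}
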